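\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diam}{diam}

\title[Hard disks with long-range attraction]{Hard disks with long-range attraction:\\ finite crystallization and Wulff shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider $N$ hard disks in the plane that attract each other through a pair potential of infinite range. We assume that the attraction is steep at contact and has a weak tail of order $r^{-p}$, $p>5$. We prove that, for every $N$, all minimizers are subsets of the triangular lattice. This covers the potential $-r^{-q}$ for large $q$, the attractive Yukawa potential with short screening length, and the sticky disk with a weak van der Waals tail. We then determine the minimal energy up to a bounded error, and show that minimizers differ from an explicit Wulff shape by $O(N^{3/4})$ particles. The proof combines an energy decomposition for the bond graph with two isoperimetric inequalities for its outer boundary.

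\vskip5pt\noindent\textsc{Keywords:} Crystallization; long-range interactions; sticky disk; planar graphs; Wulff shape.

\vskip5pt\noindent\textsc{MSC class:} 82D25 (primary); 52C15, 52A40, 05C10 (secondary).
\end{abstract}
\maketitle

\section{Introduction}

Hard disks with an attractive interaction are a basic model for the formation of planar crystals. Let $\A_N$ be the family of sets $X\subset\R^2$ of $N$ points with mutual distances at least $1$. The energy of $X\in\A_N$ is
\begin{equation}\label{energy}
\E(X):=\frac12\sum_{x,y\in X,\ x\ne y}V(|x-y|).
\end{equation}
One speaks of \emph{finite crystallization} if all minimizers of $\E$ in $\A_N$ lie on a lattice. For the \emph{sticky disk}, where $V(1)=-1$ and $V=0$ on $(1,\infty)$, this was proved by Heitmann and Radin \cite{HR}, using Harborth's count of contacts \cite{Har}. Radin \cite{Rad} replaced the jump of $V$ by a steep affine ramp. De Luca and Friesecke \cite{DF} found a proof based on an energy decomposition for planar graphs. Del Nin and De Luca used it to sharpen Radin's theorem \cite{DD1}, and extended it to the sticky disk in the sup norm \cite{DD2}. Finite crystallization in the square lattice is also known for three-body energies \cite{MPS,FK}. In all these results a particle interacts only with its immediate neighbors.

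For potentials of infinite range, the known theorems are of a different kind. Theil \cite{Theil} identified the energy per particle as $N\to\infty$, and the minimizers under periodic or Dirichlet conditions; see \cite{EL,BDP} for other lattices and \cite{BL} for a survey. The recent preprints on universal optimality \cite{OAI} and on the Wigner crystal \cite{MS} also concern bulk energies or periodic boxes. These results do not decide whether a free cluster of $N$ particles has defects.

Here we prove finite crystallization for attractive potentials of infinite range. Given $p>5$ and $\eps>0$, we consider potentials $V:[1,\infty)\to[-1,0]$ with $V(1)=-1$ such that
\begin{align}
-V(r)&\le\max\Big\{1-\frac{r-1}{\eps},\ \eps r^{-p}\Big\}&&\text{for }r\ge1,\tag{V1}\label{V1}\\
|V(r')-V(r)|&\le r^{-p}(r'-r)&&\text{for }\tfrac32\le r\le r'.\tag{V2}\label{V2}
\end{align}
Theorem \ref{main} states that, if $\eps$ is small in terms of $p$ only, then \emph{for every $N$ every minimizer of $\E$ in $\A_N$ is congruent to a subset of the triangular lattice}. As far as we know, this is the first finite crystallization theorem in the plane for an attraction of infinite range. It applies to
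\begin{equation}\label{examples}
V(r)=-r^{-q}\quad\text{(Sutherland)},\qquad V(r)=-\frac{e^{-q(r-1)}}{r}\quad\text{(Yukawa)}
\end{equation}
for all large $q$. Indeed, take $p=6$. For large $q$ both potentials satisfy \eqref{V2}, and $-V(r)\le\eps r^{-6}$ for $r\ge1+\eps/2$; on $[1,1+\eps/2]$, condition \eqref{V1} follows from the convexity of $-V$. The theorem also applies to the sticky disk with the tail $-\eps r^{-6}$.

In Theorem \ref{shape} we show that the minimal energy is $e_*N+\gamma\sqrt N+O(1)$, with explicit constants $e_*$ and $\gamma$, and that minimizers differ from a dilate of an explicit convex body $W$ by $O(N^{3/4})$ particles. For the sticky disk, $W$ is a hexagon, and the convergence and its rate are due to \cite{AFS} and \cite{Sch}.

The difficulty is the uniformity in $N$. A defect costs an energy of order one, whereas the tail contributes an amount of order $\eps\sqrt N$ to the surface energy. So the tail is not a small perturbation, and it changes the optimal shape: for the potentials \eqref{examples}, $W$ has a side in every lattice direction. In particular, the induction of Harborth, which removes one layer of particles at a time, is no longer sharp.

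We work instead with the polygon $\Pi$ that bounds the bond graph, introduced in Section \ref{sec:prelim}. In Section \ref{sec:dec} we add the tail to the decomposition of \cite{DF}. As in \cite{Theil}, distant pairs are labelled by lattice vectors. The new point is that we keep the surface contribution of the tail, and bound it from below by a weighted sum of widths of $\Pi$. The error is $\eps$ times the amount of defects, with no term of order $\sqrt N$. In Section \ref{sec:cryst} we replace the irregular arcs of $\partial\Pi$ by chords and apply the Wulff inequality. This bounds the total amount of defects independently of $N$. A comparison with a lattice configuration then removes the remaining defects, and finally all elastic strain. The idea of using first the Euclidean and then a crystalline isoperimetric inequality comes from the work of Lavoll\'ee and Swanepoel on matchstick graphs \cite{LS}. Section \ref{sec:shape} treats the limit shape.

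We close with the limits of the result. We do not compute the admissible values of $\eps$, and we do not claim that $p>5$ is optimal. Smooth wells, such as the Lennard-Jones potential, are not covered. For them the conclusion itself has to be weakened, because pieces of the lattice need not be in equilibrium. For example, a rhombus made of two equilateral triangles of side $a$ is critical only if $V'(a)=V'(\sqrt3a)=0$.

\section*{Notation}
\begin{center}
\begin{tabular}{l|l|l}
\textbf{Symbol}&\textbf{Meaning}&\textbf{Defined in}\\\hline
$\F$, $f_N$&Excess energy; its infimum on the lattice&\S\ref{ss:lattice}\\
$H$, $T$, $\Per_V$&Nearest-neighbor, tail and total perimeter&\eqref{HT}\\
$\Pi$, $P$&Main polygon; number of its edges&\S\ref{ss:graph}\\
$\mu$, $J$, $S$&Defects inside and outside $\Pi$; total stretch&\S\ref{ss:graph}\\
$Y$&$\mu+J+S$&\S\ref{ss:graph}\\
$Q$, $G$&Detours and misorientation of $\partial\Pi$&\S\ref{ss:graph}
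\end{tabular}
\end{center}
Throughout, $p>5$ is fixed, $V$ is as above, and $\eps$ is small. The constants $C$, and those implicit in $O(\cdot)$, depend only on $p$. The area of a set $K$ is $|K|$.

\section{Preliminaries on lattices and planar graphs}\label{sec:prelim}

\subsection{Lattice configurations}\label{ss:lattice}
Let $\T$ be the triangular lattice with unit spacing and let $\omega:=\sqrt3/2$ be its area per site. For $v\in\T\setminus\{0\}$ set $w_v:=-V(|v|)$. Thus $w_v=1$ if $|v|=1$, and $0\le w_v\le\eps|v|^{-p}$ otherwise. We define
\[
e_*:=-\frac12\sum_vw_v,\qquad \F(X):=\E(X)-e_*\#X,\qquad f_N:=\inf\{\F(A):A\subset\T,\ \#A=N\}.
\]
For a finite set $A\subset\T$ we have
\begin{equation}\label{Flat}
\F(A)=\frac12\sum_vw_v\,\#\{x\in A:x+v\notin A\}.
\end{equation}
For a compact set $K$, let $\ell_v(K)$ be the difference between the maximum and the minimum of $\det(v,\cdot)/\omega$ on $K$, and set
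\begin{equation}\label{HT}
H(K):=\frac12\sum_{|v|=1}\ell_v(K),\qquad T(K):=\frac12\sum_{|v|>1}w_v\ell_v(K),\qquad\Per_V:=H+T.
\end{equation}
These quantities are monotone and depend only on $\conv K$. Let
\begin{equation}\label{W}
W:=\frac14\sum_vw_v[-v,v],\qquad\gamma:=2\sqrt{|W|/\omega}=\sqrt{12}+O(\eps).
\end{equation}
For convex $K$ we have $\Per_V(K)=\frac2\omega\mathsf A(K,W)$, where $\mathsf A$ is the mixed area. Minkowski's inequality $\mathsf A(K,W)^2\ge|K||W|$ (see \cite{Schn}) gives the Wulff inequality
\begin{equation}\label{wulff}
\Per_V(K)^2\ge\gamma^2|K|/\omega,
\end{equation}
with equality for dilates of $W$.

The norm $\|y\|:=\frac1{4\omega}\sum_{|v|=1}|\det(v,y)|$ has a regular hexagon as its unit ball and is integer-valued on $\T$. Let $g(y)\in[0,\pi/6]$ be the angle between $y$ and the closest unit vector of $\T$. Then
\[
|y|\le\|y\|\le\min\Big\{\tfrac2{\sqrt3},\,1+g(y)\Big\}|y|.
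\]
If $h(\Gamma)$ is the length of a closed polygonal curve $\Gamma$ in this norm, then $H(\Gamma)\le h(\Gamma)$.

\begin{lemma}\label{reservoir}
The following facts hold.
\begin{enumerate}
\item The sequence $f_N$ is nondecreasing, and $f_N\le\gamma\sqrt N+C$.
\item Let $K$ be a convex polygon with vertices in $\T$ that contains $n$ lattice points. If $N\le n+(\sqrt n-1)/2$, then $f_N\le4+\Per_V(K)+C\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $x$ is a vertex of $\conv A$, then $A$ contains at most one of $x\pm v$ for each $v$. Hence removing $x$ does not increase $\F$, and $f_N$ is nondecreasing. If $K$ is convex, at most $\ell_v(K)+|v|$ cosets $x+\Z v\subset\T$ meet $K$, and each contributes one point to the count in \eqref{Flat} for $A=\T\cap K$. Therefore
\begin{equation}\label{convexbound}
\F(\T\cap K)\le3+\Per_V(K)+C\eps.
\end{equation}
A dilate of $W$ with area $\omega(\sqrt N+C)^2$ contains at least $N$ lattice points, and (1) follows.

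(2) There is a unit vector $a\in\T$ such that $A:=\T\cap K$ meets at least $\sqrt n$ lines parallel to $a$. So $A^+:=(A+a)\setminus A$ has at least $\sqrt n$ points. For the other two lattice directions $v_1,v_2$, let $\lambda_i:=\pm\det(v_i,\cdot)/\omega$, with $\lambda_i(a)=1$. At most one point of $A^+$ satisfies $\lambda_i>\max_K\lambda_i$ for both $i$. Hence, for some $i$, at least $(\sqrt n-1)/2$ points of $A^+$ satisfy $\lambda_i\le\max_K\lambda_i$. Adding them to $A$ increases $H$ by at most $1$ and $T$ by at most $C\eps$. Apply \eqref{convexbound} to the new convex hull, and use (1).
\end{proof}

\subsection{The bond graph}\label{ss:graph}
Two particles of $X\in\A_N$ are \emph{bonded} if their distance is at most $1+\eps$. The bonds, drawn as segments, form a plane graph. The \emph{stretch} of a bond $e$ is $s(e):=(|e|-1)/\eps\in[0,1]$, and $S$ is the sum of all stretches. By \eqref{V1},
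\begin{equation}\label{bond}
V(|e|)\ge-1+(1-\eps)s(e)\ \text{ for bonds},\qquad V(r)\ge-\eps r^{-p}\ \text{ for }r>1+\eps.
\end{equation}

For a face $F$, let $k(F)$ be the number of edges along its boundary, where wire edges count twice. If $F$ is bounded and $\partial F$ has $i$ interior components, its \emph{defect} is $\mu(F):=k(F)-3+3i$. Triangular faces, which we call \emph{triangles}, have defect zero. Every other bounded face satisfies
\begin{equation}\label{face}
\mu(F)\ge1,\qquad\#(X\cap\partial F)\le4\mu(F),\qquad\diam F\le2(1+\eps)\mu(F).
\end{equation}

Suppose that the graph contains a cycle. Among the closed polygons bounded by cycles, let $\Pi_0,\Pi_1,\dots$ be those that are maximal under inclusion. They have disjoint interiors, and their edges border the unbounded face $F_\infty$. Let $P_i$ be the number of edges of $\Pi_i$, with $P_0$ the largest. We write $\Pi:=\Pi_0$ and $P:=P_0$. If $b$ is the number of bonds and $\kappa$ is the number of components of $\partial F_\infty$, Euler's formula gives, as in \cite{DF,DD2},
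\begin{equation}\label{euler}
3N-b=3+P+\mu+J,
\end{equation}
where, summing over bounded faces,
\[
\mu:=\sum_{F\subset\Pi}\mu(F),\qquad J:=3(\kappa-1)+(k(F_\infty)-P)+\sum_{F\not\subset\Pi}\mu(F).
\]
Note that $J\ge\sum_{i\ge1}P_i$. Moreover, $J=0$ if $X\subset\Pi$, and $J\ge2$ otherwise. We set
\[
Y:=\mu+J+S.
\]
There are at least $b-N+1$ bounded faces, and at most $\mu+J$ of them are not triangles. Each triangle has area at least $\omega/2$. By \eqref{euler},
\begin{equation}\label{area}
N\le\frac1\omega\sum_i|\Pi_i|+\frac P2+\mu+J+1.
\end{equation}

A \emph{detour} is an arc of $\partial\Pi$ with $L\le P/2$ edges whose endpoints are at distance less than $L/10$. Let $Q$ be the number of edges that lie on some detour. Two vertices of $\partial\Pi$ at distance $d$ are joined by an arc with at most $10d+Q$ edges. If one of them lies on no detour, then $10d$ edges suffice. Finally, we set $G:=\sum_{e\subset\partial\Pi}g(e)$. Unlike $Y$ and $Q$, this quantity changes when $X$ is rotated.

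A particle is \emph{singular} if it lies on a detour, or on a bounded face that is not a triangle, or on $\partial F_\infty\setminus\Pi$. There are at most $C(\mu+J+Q)$ singular particles.

\subsection{Chains of triangles}
A \emph{chain} is a sequence of distinct triangles in which consecutive ones share a bond. For a bond $e$, let $\theta(e)\in\R/\frac\pi3\Z$ be its direction. Let $R_e$ be a rotation by the angle $g(e)$ that makes a unit vector of $\T$ parallel to $e$. Within a triangle, the three values of $\theta$ differ by at most $C\eps$ times the total stretch of its sides. Summing along a chain, we obtain the following fact.
\begin{equation}\label{chain}
\parbox{0.84\textwidth}{If a chain contains $e$ and its bonds have total stretch $\sigma$, then each of its bonds, as a vector, lies within $C\eps\sigma$ of a unit vector of $R_e\T$.}
\end{equation}

\begin{lemma}\label{local}
Let $x\in X$ and $r\ge2$, and suppose that $B(x,50r)$ contains no singular particle. If $y\in X\cap B(x,r)$, then any bond at $x$ is joined to any bond at $y$ by a chain of at most $Cr$ triangles inside $B(x,50r)$. If $x\in\Pi$, then $y\in\Pi$.
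\end{lemma}
\begin{proof}
A nonsingular particle is either surrounded by triangles or is a vertex of $\partial\Pi$. In the second case, if a bond leaves $\Pi$ from it, then the first such bond in cyclic order borders $F_\infty$ and ends at a singular particle. Hence, in $B(x,48r)$, the triangles at each particle form a single fan, and the union $U$ of all closed triangles has boundary $\partial\Pi$, with $U$ on the inner side.

If the segment $[x,y]$ does not meet $\partial\Pi$, it lies in $U$. Otherwise, replace the part between its first and last points on $\partial\Pi$ by the shorter arc of $\partial\Pi$ between them. This arc has at most $10(r+2)+2$ edges, and the resulting curve lies in $U\cap\Pi$. In both cases we get a curve of length at most $30r$, and the triangles that meet it contain the required chain.
\end{proof}

The next lemma says that a family of faces of small total diameter can only cut off short arcs of $\partial\Pi$.

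\begin{lemma}\label{cut}
Suppose that any two vertices of $\partial\Pi$ at distance at most $d$ are joined by an arc with fewer than $P/4$ edges. Let $\M$ be a family of faces in $\Pi$ that contains all non-triangular faces in $\Pi$ and satisfies $\sum_{F\in\M}\diam F\le d$. Then there are disjoint arcs $I_j\subset\partial\Pi$, possibly reduced to a vertex, with the following properties.
\begin{enumerate}
\item The arc $I_j$ has $L_j<P/4$ edges, and the distances $c_j$ between the endpoints satisfy $\sum_jc_j\le\sum_{F\in\M}\diam F$.
\item Any two edges of $\partial\Pi$ outside these arcs are joined by a chain of triangles not in $\M$. For the two edges adjacent to $I_j$, the triangles can be chosen to touch faces of $\M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call \emph{cluster} a connected component of $\bigcup_{F\in\M}\overline F$. The vertices that a cluster has on $\partial\Pi$ are at mutual distance at most $d$. So they are pairwise less than $P/4$ edges apart, and they all lie on an arc with fewer than $P/4$ edges whose endpoints belong to the cluster. By planarity, the arcs of different clusters are nested or disjoint. Let the $I_j$ be the maximal ones. Then (1) holds.

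A vertex of $\partial\Pi$ outside all the $I_j$ belongs to no cluster, so its two boundary edges are joined by its fan of triangles. To join the two edges adjacent to $I_j$, follow inside $\Pi$ the boundary of a thin neighborhood of the corresponding cluster. This curve crosses only faces that touch the cluster and are not part of it. Such faces are triangles not in $\M$, which proves (2).
\end{proof}

\section{Energy decomposition with a long-range tail}\label{sec:dec}

The following inequality holds for all configurations, not only for those of low energy.

\begin{proposition}\label{dec}
If the bond graph of $X\in\A_N$ contains a cycle, then
\begin{equation}\label{deceq}
\F(X)\ge3+P+Y+T(\Pi)-C\eps(1+Y+Q+G).
\end{equation}
\end{proposition}
\begin{proof}
Write $D_0:=Y+Q+G$. By \eqref{bond} and \eqref{euler}, the bonds contribute at least $-3N+3+P+Y-\eps S$ to $\E(X)$. It remains to prove that
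\begin{equation}\label{tailgoal}
\E_{\rm tail}\ge-\frac N2\sum_{|v|>1}w_v+T(\Pi)-C\eps(1+D_0),
\end{equation}
where $\E_{\rm tail}$ is the energy of the non-bonded pairs.

\smallskip\noindent\emph{Step 1: regular points.}
For $z\in\R^2$ and $r\ge2$, let $\sigma(z,r)$ be the total stretch of the bonds in $B(z,50r)$. We call $z$ \emph{$r$-regular} if this ball contains no singular particle and $r\sigma(z,r)\le\sigma_0$, where $\sigma_0$ is a small constant. Both $\int\sigma(z,r)\,dz$ and $\sum_{x\in X}\sigma(x,r)$ are at most $Cr^2S$. Hence the set of points that are not $r$-regular has area at most $Cr^3D_0$, and contains at most $Cr^3D_0$ particles.

For each non-isolated particle $x$, fix a bond $e_x$ at $x$ and put $R_x:=R_{e_x}$. Let $x$ be $r$-regular and $y\in X\cap B(x,r)$. By Lemma \ref{local} and \eqref{chain}, if $\sigma_0$ is small enough, there is a unique $v(x,y)\in\T$ with
\begin{equation}\label{label}
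|y-x-R_xv(x,y)|\le C\eps r\sigma(x,r)\le\eps/2.
\end{equation}
In the same way,
\begin{equation}\label{gcompare}
g(e_x)\le g(e)+C\eps\sigma(x,r)\qquad\text{for every bond $e$ at $y$.}
\end{equation}

\smallskip\noindent\emph{Step 2: labelling the pairs.}
We call an ordered non-bonded pair $(x,y)$ regular if $x$ is $2|x-y|$-regular. Consider the pairs with $r\le|x-y|<2r$, where $r=1,2,4,\dots$. At most $Cr^5D_0$ of them are not regular, and each has energy at least $-\eps r^{-p}$. For a regular pair, \eqref{label} shows that $v:=v(x,y)$ has length greater than $1$. By \eqref{V2},
\[
V(|x-y|)\ge-w_v-C\eps r^{1-p}\sigma(x,4r).
\]
The errors at scale $r$ therefore add up to at most $C\eps r^{5-p}D_0$, which is summable because $p>5$. For fixed $x$, different particles $y$ have different labels. Let $X_v$ be the set of particles $x$ for which some regular pair $(x,y)$ has label $v$. We have shown that
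\[
\E_{\rm tail}\ge-\frac12\sum_{|v|>1}w_v\,\#X_v-C\eps D_0.
\]
Since $\sum_{|v|>1}w_v|v|^3\le C\eps$, the bound \eqref{tailgoal} will follow from
\begin{equation}\label{missing}
N-\#X_v\ge\ell_v(\Pi)-C|v|^3(1+D_0).
\end{equation}
Fix $v$ and put $r:=|v|$. Let $\mathsf V$ be the Voronoi hexagon of the origin in $\T$, and set
\[
\Omega:=\Pi\cup\big((X\cap\Pi)+\mathsf V\big),\qquad\Omega_v:=\{z\in\Omega:z+v\notin\Omega\}.
\]
We prove \eqref{missing} by estimating $|\Omega_v|$ from both sides.

\smallskip\noindent\emph{Step 3: lower bound on $|\Omega_v|$.}
The lines parallel to $v$ that meet $\Pi$ fill a strip of width $\omega\ell_v(\Pi)/r$. If such a line contains a segment of length $r$ in $\Pi$, then every set $z+\Z v$ on it meets $\Omega$ and has a last point there. So the line meets $\Omega_v$ in a set of length at least $r$.

Now take a line without such a segment, through no vertex, and at distance more than $20r$ from both sides of the strip. Choose a vertex of $\Pi$ on each side of the strip. Some chord of $\Pi$ on the line separates these two vertices, and it is shorter than $r$. The vertices nearest to its endpoints are at distance less than $3r$, while both arcs between them have more than $30r$ edges. Hence the line passes within distance $1$ of a detour. These lines fill a width of at most $CQ$, so
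\begin{equation}\label{Omlow}
|\Omega_v|\ge\omega\ell_v(\Pi)-40r^2-CrQ.
\end{equation}

\smallskip\noindent\emph{Step 4: upper bound on $|\Omega_v|$.}
Every $z\in\Omega_v$ is within distance $r+1$ of $\partial\Pi$. After discarding an area of at most $Cr^3D_0$, we may assume that $z$ is $10r$-regular. Each particle $x$ within distance $2$ of $z$ is then $5r$-regular, and there is an edge $e'_x\subset\partial\Pi$ within distance $r+3$ of $x$. Put
\[
\rho(x):=r\big(g(e'_x)+\eps\sigma(x,5r)\big).
\]
Each boundary edge is used by at most $Cr^2$ particles, so $\sum_x\rho(x)\le Cr^3D_0$. There are three cases.
\begin{itemize}
\item $z\in x+\mathsf V$ with $x\notin X_v$. Such points fill an area of at most $\omega(N-\#X_v)$.
\item $z\in x+\mathsf V$ with $x\in X_v\cap\Pi$. Let $y$ be the particle with label $v$. Then $y\in\Pi$ by Lemma \ref{local}, and $|y-x-v|\le C\rho(x)$ by \eqref{label} and \eqref{gcompare}. Since $z\notin y-v+\mathsf V$, such points fill an area of at most $C\rho(x)$ for each $x$.
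\item $z\in\Pi\setminus((X\cap\Pi)+\mathsf V)$. Then $z$ lies in a triangle; let $x$ be one of its vertices. By \eqref{chain} and \eqref{gcompare}, this triangle is within $C\rho(x)$ of a translated lattice triangle. The three translates of $\mathsf V$ at its vertices cover all of it except for an area of at most $C\rho(x)$.
\end{itemize}
Thus $|\Omega_v|\le\omega(N-\#X_v)+Cr^3D_0$. Together with \eqref{Omlow}, this proves \eqref{missing}.
\end{proof}

\section{Crystallization}\label{sec:cryst}

This section contains the proof of the main theorem.

\begin{theorem}\label{main}
For every $p>5$ there is $\eps_0>0$ with the following property. Let $V:[1,\infty)\to[-1,0]$ satisfy $V(1)=-1$, \eqref{V1} and \eqref{V2} with $\eps\le\eps_0$. Then, for every $N$, the energy $\E$ has a minimizer in $\A_N$, and every minimizer is a subset of $\T$ up to a rigid motion. If $N\ge3$, it consists of all the lattice points in a simple polygon whose sides are unit edges of $\T$.
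\end{theorem}

In the next two subsections we assume that $N\ge N_0$, with $N_0$ large and depending only on $p$, and that $X\in\A_N$ satisfies
\begin{equation}\label{almost}
\F(X)\le f_N+\eps.
\end{equation}
The bond graph of $X$ contains a cycle. Otherwise $\E(X)\ge-N-C\eps N$, which contradicts Lemma \ref{reservoir}(1) because $e_*\le-3$. By Proposition \ref{dec} and Lemma \ref{reservoir}(1), for every orientation of $X$,
\begin{equation}\label{star}
P+Y+T(\Pi)\le\gamma\sqrt N+C+C\eps(Y+Q+G).
\end{equation}

\subsection{The amount of defects is bounded}
We use the Euclidean isoperimetric inequality in the following form: the convex hull of a closed curve of length $l$ has area at most $l^2/4\pi$. The relevant constant is
\[
\frac{12}{4\pi\omega}=1.1026\ldots<1.103.
\]

\begin{lemma}\label{apriori}
We have $C^{-1}\sqrt N\le P\le C\sqrt N$ and $Y\le0.053P$. Moreover, any two vertices of $\partial\Pi$ at distance at most $0.11P$ are joined by an arc with fewer than $P/4$ edges.
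\end{lemma}
\begin{proof}
Since $Q+G\le2P$, \eqref{star} gives $P+Y\le(\sqrt{12}+C\eps)\sqrt N+C$. We also have $\sum_{i\ge1}P_i^2\le J\min\{J,P\}$. By \eqref{area} and the isoperimetric inequality, for small $\eps$ and large $N_0$,
\begin{equation}\label{crude}
(P+Y)^2\le1.103\,\big(P^2+J\min\{J,P\}\big).
\end{equation}
So $y:=Y/P$ satisfies $(1+y)^2\le1.103(1+y\min\{y,1\})$. This excludes $y\ge1$, and then gives $2y\le0.103(1+y^2)$. Hence $y\le0.103$ and, substituting again, $y\le0.053$. The lower bound on $P$ follows from \eqref{area}.

Suppose that two vertices at distance at most $0.11P$ split $\partial\Pi$ into two arcs, both with at least $P/4$ edges. Close each arc with the segment between the two vertices. The convex hulls of the two closed curves cover $\Pi$. Since $0.36^2+0.86^2<0.87$, we may then replace $P^2$ by $0.87P^2$ on the right-hand side of \eqref{crude}. This is impossible, because $1.103(0.87+0.053^2)<1$.
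\end{proof}

We now select an orientation. For $t\in\R/\frac\pi3\Z$, let $n(t)$ be the number of triangles whose three values of $\theta$ span a short interval containing $t$. Then $\int n(t)\,dt\le C\eps S$. By averaging, we can divide $\R/\frac\pi3\Z$ into equal intervals, of length between $\sqrt\eps$ and $2\sqrt\eps$, whose endpoints $t_i$ are not values of $\theta$ and satisfy
\begin{equation}\label{partition}
\sum_in(t_i)\le C\sqrt\eps\,S.
\end{equation}
Let $\M$ consist of the non-triangular faces in $\Pi$ and of the triangles in $\Pi$ counted in \eqref{partition}. By \eqref{face},
\begin{equation}\label{diamM}
\sum_{F\in\M}\diam F\le2(1+\eps)\mu+C\sqrt\eps\,S\le2(1+\eps)Y\le0.107P.
\end{equation}
So Lemma \ref{cut} applies with $d=0.11P$. Let $I_j$, $L_j$, $c_j$ be as in that lemma, and put $L:=\sum_jL_j$. We call an edge of $\partial\Pi$ \emph{principal} if it lies on no $I_j$. Along a chain of triangles not in $\M$, the direction $\theta$ stays in one interval of the partition. Hence all principal edges have their direction in the same interval $\mathcal I$. We rotate $X$ so that $0\in\mathcal I$ and $0$ is a median of $\theta$ over the principal edges.

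\begin{lemma}\label{trace}
The sum $G_0$ of $g(e)$ over the principal edges is at most $C\sqrt\eps\,(Y+Q)$.
\end{lemma}
\begin{proof}
For $t\in\mathcal I$, count the principal edges with $\theta<t$ and those with $\theta>t$, and let $m(t)$ be the smaller number. Since $0$ is a median, $G_0=\int_{\mathcal I}m(t)\,dt$. It is enough to show that
\[
m(t)\le C\big(Y+Q+n(t)\big)\qquad\text{for almost every }t\in\mathcal I.
\]
Add to $\M$ the triangles in $\Pi$ counted by $n(t)$. If the total diameter now exceeds $0.11P$, then \eqref{diamM} gives $m(t)\le P\le Cn(t)$. Otherwise we apply Lemma \ref{cut} to the enlarged family. The principal edges outside the new arcs all lie on one side of $t$, so $m(t)$ is at most the number of edges on the new arcs. Each new arc is a detour, or has at most ten times as many edges as the length of its chord. The claim follows from Lemma \ref{cut}(1) and \eqref{diamM}.
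\end{proof}

\begin{proposition}\label{bounded}
We have $Y+Q+L\le C$.
\end{proposition}
\begin{proof}
Let $D:=Y+Q+L$, and note that $G\le G_0+L\le CD$ and $D\le CP$.

\smallskip\noindent\emph{Step 1: replacing arcs by chords.}
Take any edge-disjoint arcs of $\partial\Pi$, with $L'_j$ edges and chords of length $c'_j$, such that $\sum_jL'_j\le D$. Let $\Gamma$ be the closed curve obtained from $\partial\Pi$ by replacing each arc by its chord, and let $h:=h(\Gamma)$. Then $|P+Y-h|\le CD$.

Winding numbers show that $\Pi$ is covered by $\conv\Gamma$ and by the convex hulls of the arcs. Moreover $\Per_V(\conv\Gamma)\le h+T(\Pi)$. Combining \eqref{area}, the Wulff inequality \eqref{wulff} for $\conv\Gamma$, and the Euclidean inequality for the other pieces, we get
\[
\gamma^2N\le\big(h+T(\Pi)\big)^2+1.103\Big(\sum_j(L'_j+c'_j)^2+J^2\Big)+CP.
\]
On the other hand, \eqref{star} gives $(P+Y+T(\Pi))^2\le\gamma^2N+CP(1+\eps D)$. When we combine the two inequalities, the terms $T(\Pi)^2$ cancel. The remaining term in $T(\Pi)$ is $2T(\Pi)(P+Y-h)=O(\eps PD)$. Therefore
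\begin{equation}\label{master}
(P+Y)^2-h^2\le1.103\Big(\sum_j(L'_j+c'_j)^2+J^2\Big)+CP(1+\eps D).
\end{equation}

\smallskip\noindent\emph{Step 2: the arcs $I_j$.}
Put $\bar c_j:=c_j/(1+\eps)$ and $u_j:=L_j-\bar c_j\in[0,P/4]$, and let $\bar c$ and $u$ be their sums. Then $u\le P$, and $\bar c\le2Y\le0.106P$ by \eqref{diamM}. Since $2/\sqrt3<1.155$, Lemma \ref{trace} gives
\[
h\le P-L+1.155\,\bar c+C\sqrt\eps\,D\le P-u+0.31Y+C\sqrt\eps\,D.
\]
Up to an error $C\sqrt\eps\,PD$, the left-hand side of \eqref{master} is thus at least
\[
(u+0.69Y)(2P-u+1.31Y)\ge uP+1.38YP-0.69uY\ge0.96\,uP+1.38\,YP.
\]
For the right-hand side, we use $L_j+c_j\le(1+\eps)(u_j+2\bar c_j)$ and
\[
\sum_j(u_j+2\bar c_j)^2+J^2\le\tfrac14uP+4u\bar c+4\bar c^2+J^2\le0.674\,uP+0.901\,YP.
\]
After multiplication by $1.103(1+\eps)^2$, this is at most $0.75\,uP+YP$. Hence $0.21u+0.38Y\le C(1+\sqrt\eps\,D)$. As $L\le u+2Y$, we obtain
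\begin{equation}\label{YL}
Y+L\le C(1+\sqrt\eps\,D).
\end{equation}

\smallskip\noindent\emph{Step 3: the detours.}
By Vitali's covering argument, there are edge-disjoint detours with a total of $Q'\ge Q/3$ edges. Their chords are shorter than $0.05P$, so each has fewer than $P/4$ edges by Lemma \ref{apriori}. For this family,
\[
h\le P-0.88\,Q'+G+C\eps S,\qquad1.103\sum_j(L'_j+c'_j)^2\le1.103\cdot1.21\cdot\tfrac14PQ'\le0.34\,PQ'.
\]
Since $P^2-(P-0.88Q')^2\ge0.88PQ'$, \eqref{master} yields $0.54\,Q'\le C(1+Y+G+\eps D)$. By Lemma \ref{trace} and \eqref{YL}, $Q\le C(1+\sqrt\eps\,D)$. Adding \eqref{YL}, we get $D\le C(1+\sqrt\eps\,D)$, and so $D\le C$ for small $\eps$.
\end{proof}

\subsection{There are no defects}

\begin{proposition}\label{nodefects}
We have $\mu=J=0$.
\end{proposition}
\begin{proof}
By Proposition \ref{bounded}, the integer on the left of \eqref{partition} is zero. So $\M$ consists of the non-triangular faces in $\Pi$, and $\sum_jc_j\le2(1+\eps)\mu$. Also $G_0\le C\sqrt\eps$ and $G\le C$.

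\smallskip\noindent\emph{Step 1: a lattice competitor.}
By Lemma \ref{cut}(2), the endpoints of $I_j$ are joined by a chain of boundedly many triangles, all with directions in $\mathcal I$. Hence the chord of $I_j$, as a vector, is within $C\sqrt\eps$ of some $d_j\in\T$. Each principal edge $e$ is within $g(e)+\eps s(e)$ of a unit vector of $\T$. All these errors add up to at most $C\sqrt\eps<1$, so the rounded vectors have sum zero. After translating $X$, we obtain a closed polygonal curve $\Gamma$ with vertices in $\T$, each within $C\sqrt\eps$ of the corresponding vertex of $\partial\Pi$. Its convex hull $K$ satisfies
\begin{equation}\label{PerK}
\Per_V(K)\le P+\sum_j\big(\|d_j\|-L_j\big)+T(\Pi)+C\eps.
\end{equation}

To count the lattice points in $K$, replace each side $d_j$ of $\Gamma$ by a shortest lattice path. Distinct particles have distinct rounded positions, so every self-intersection of the resulting path involves one of the $O(1)$ inserted vertices. Since $Q\le C$, each self-intersection closes a loop with $O(1)$ edges. Erasing these loops leaves a simple lattice polygon with $P+O(1)$ unit edges and area $|\Pi|+O(\sqrt\eps\,P+1)$. All but $O(1)$ of its lattice points lie in $K$. By Pick's formula and \eqref{area},
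\[
\#(\T\cap K)\ge\frac{|\Pi|}\omega+\frac P2-C\sqrt\eps\,P-C\ge N-C\sqrt{\eps N}-C.
\]
So Lemma \ref{reservoir}(2) applies, and $f_N\le4+\Per_V(K)+C\eps$.

\smallskip\noindent\emph{Step 2: comparison.}
Combining this bound with \eqref{deceq}, \eqref{almost} and \eqref{PerK}, we find
\begin{equation}\label{Zineq}
Z+S\le1+C\eps,\qquad\text{where }Z:=J+\mu+\sum_j\big(L_j-\|d_j\|\big).
\end{equation}
The number $Z$ is an integer, so $Z\le1$. We have $\|d_j\|\le\frac2{\sqrt3}c_j+C\sqrt\eps$ and $c_j\le(1+\eps)L_j$, while $\sum_jc_j\le2(1+\eps)\mu$. Hence
\[
Z\ge J+0.69\mu-C\sqrt\eps.
\]
It follows that $\mu\le1$, and that $J=0$, because $J\ne1$.

\smallskip\noindent\emph{Step 3: the case $\mu=1$.}
In this case $Z=1$, so $S\le C\eps$ by \eqref{Zineq}. The only non-triangular bounded face is a quadrilateral. Its sides have length $1+O(\eps S)$ and its diagonals have length at least $1$. So it is convex, with angles between $\pi/3-C\eps$ and $2\pi/3+C\eps$.

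Suppose that one of its vertices is interior to $\Pi$. All other angles at that vertex are $\pi/3+O(\eps S)$, so the angle of the quadrilateral is $\pi/3$ or $2\pi/3$ up to $O(\eps^2)$. Then one diagonal has length $1+O(\eps^2)$ and is a bond, which is a contradiction.

So all four vertices lie on $\partial\Pi$, where they occur in the same cyclic order as on the quadrilateral. The arc $I_1$ contains all of them. It therefore has at least three edges, and its chord is a side of the quadrilateral. Thus $\|d_1\|=1$ and $Z\ge3$, again a contradiction.
\end{proof}

\subsection{There is no strain}
The last lemma holds for all $N\ge3$.

\begin{lemma}\label{straight}
Let $M>0$, and let $\eps$ be small in terms of $p$ and $M$. Suppose that $X\in\A_N$ satisfies $\mu=J=0$ and $S+Q\le M$. Then there is a set $\widehat X\subset\T$ of $N$ points, with connected bond graph, such that
\[
\E(X)\ge\E(\widehat X)+S/2.
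\]
If $S=0$, then $X$ is congruent to $\widehat X$.
\end{lemma}
\begin{proof}
In this proof $C$ also depends on $M$. The polygon $\Pi$ contains $X$ and is tiled by triangles with angles $\pi/3+O(\eps)$, so each interior vertex has degree $6$. Since $\Pi$ is simply connected, there is a map $x\mapsto\hat x\in\T$ that sends every triangle to a unit lattice triangle and preserves orientation.

Let $x,y\in X$ be at distance $r$. Since $Q\le M$, the construction in Lemma \ref{local} joins them by a chain of at most $Cr$ triangles in $B(x,Cr)$. By \eqref{chain},
\[
\big||\hat x-\hat y|-r\big|\le C\eps r\,\sigma(x,Cr)\le C\eps r,
\]
with $\sigma$ as in the proof of Proposition \ref{dec}. In particular $x\mapsto\hat x$ is injective. Let $\widehat X$ be its image.

By \eqref{bond}, passing from $X$ to $\widehat X$ lowers the energy of the bonds by at least $(1-\eps)S$. The energy of a non-bonded pair with $|\hat x-\hat y|=1$ does not increase. For every other pair, both distances exceed $3/2$, and \eqref{V2} bounds the increase by $C\eps r^{1-p}\sigma(x,Cr)$. Summing over dyadic values of $r$, the total increase is at most $C\eps S\sum_rr^{5-p}\le C\eps S$. This proves the inequality. If $S=0$, all triangles are equilateral with unit sides, so $x\mapsto\hat x$ is a rigid motion.
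\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The cases $N\le2$ are trivial. We claim that, for small $\eps$ and all $N\ge3$, every $X$ satisfying \eqref{almost} has $\mu=J=0$ and $S+Q\le C$. For $N\ge N_0$ this follows from Propositions \ref{bounded} and \ref{nodefects}.

For $3\le N<N_0$ we use the theorem of Harborth, Heitmann and Radin \cite{Har,HR}; see also \cite{DF}. It states that a set in $\A_N$ has at most $b_N:=\lfloor3N-\sqrt{12N-3}\rfloor$ pairs at unit distance, that this number is attained in $\T$, and that in every extremal set these pairs form a triangulation of a simple polygon. Since $V\le0$, \eqref{almost} gives $\E(X)\le-b_N+\eps$. By \eqref{bond}, $X$ has at least $b_N$ bonds if $\eps$ is small.

Suppose that the claim fails for a fixed $N$ along a sequence $\eps\to0$. We may assume that the bond graph is constant, and that each of its components converges after a translation. Placing the limits far apart, we obtain a set in $\A_N$ with at least $b_N$ unit distances. This set is extremal, so it has no further unit distances, and the bond graph triangulates a simple polygon. The same is then true of the nearby configurations in the sequence. So $\mu=J=0$, and $S+Q\le4N_0$ holds trivially. This contradiction proves the claim.

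Up to translation, only finitely many sets of $N$ lattice points have a connected bond graph. By the claim and Lemma \ref{straight}, one of them minimizes $\E$ in $\A_N$. Every minimizer satisfies \eqref{almost}, so Lemma \ref{straight} forces $S=0$. Hence it lies on a copy of $\T$, and it consists of the lattice points of $\Pi$.
\end{proof}

\section{The Wulff shape}\label{sec:shape}

Let $W$ and $\gamma$ be as in \eqref{W}, and let $W_N$ be the dilate of $W$ with area $\omega N$.

\begin{theorem}\label{shape}
Under the assumptions of Theorem \ref{main}, for every $N$,
\[
\Big|\min_{\A_N}\E-e_*N-\gamma\sqrt N\Big|\le C.
\]
Moreover, for every minimizer $X\subset\T$ there is $z\in\R^2$ such that
\[
X\subset z+(1+CN^{-1/4})W_N,\qquad\#\big(X\,\triangle\,(\T\cap(z+W_N))\big)\le CN^{3/4}.
\]
\end{theorem}
\begin{proof}
We may assume that $N\ge N_0$. Let $X\subset\T$ be a minimizer and let $K:=\conv X$. We know that $Y=G=0$ and $Q\le C$, and that $H(K)\le P$. Proposition \ref{dec} and Lemma \ref{reservoir}(1) give
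\[
\Per_V(K)-C\le\F(X)\le\gamma\sqrt N+C.
\]
By \eqref{area}, $|K|/\omega\ge N-C\sqrt N$. So \eqref{wulff} gives $\Per_V(K)\ge\gamma\sqrt N-C$, which proves the first statement. It also follows that
\[
|K|=\omega N+O(\sqrt N),\qquad\mathsf A(K,W)^2-|K||W|\le C\sqrt N.
\]

We now use a quantitative isoperimetric inequality, following the approach to fluctuation estimates in \cite{CL}. Let $r$ be the largest number such that a translate of $rW$ lies in $K$, and let $R$ be the smallest number such that a translate of $RW$ contains $K$. Bonnesen's inequality for mixed areas \cite{Fl} states that $|K|-2t\,\mathsf A(K,W)+t^2|W|\le0$ for $r\le t\le R$. Therefore
\[
|W|^2(R-r)^2\le4\big(\mathsf A(K,W)^2-|K||W|\big)\le C\sqrt N.
\]
Since $r^2|W|\le|K|$, we get $R\le\sqrt{\omega N/|W|}+CN^{1/4}$, which is the stated inclusion. The set $z+(1+CN^{-1/4})W_N$ contains $N+O(N^{3/4})$ lattice points. Both $X$ and $\T\cap(z+W_N)$ lie in it and have $N+O(\sqrt N)$ points, so the last estimate follows.
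\end{proof}

\begin{remark}
For the potentials \eqref{examples}, all the weights $w_v$ are positive. The body $W$ then has a side parallel to every vector of $\T$, and is not a polygon. Since minimizers of the sticky disk converge to a hexagon \cite{AFS}, for large $N$ the two problems have no minimizer in common, although their minimizers lie on the same lattice.
\end{remark}

\end{document}
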